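\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\lx}{\lessapprox}
\DeclareMathOperator{\osc}{osc}
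\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\err}{err}

\title[Disordered Discrete Gaussian model in three dimensions]{Membrane scaling limit for the strongly disordered Discrete Gaussian model in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the integer-valued Gaussian free field in a box of side $L$ in $\Z^3$, coupled to an i.i.d.\ Gaussian external field. Dario, Harel and Peled proved that this surface is flat at low temperature and weak disorder. We determine its scaling limit at strong disorder, both at zero and at positive temperature. The surface stays within uniform distance $O(L^{0.499})$ of a deterministic multiple of the real-valued ground state with the same disorder. Consequently, the variance of the height at the origin is asymptotic to a constant times $L$, and the rescaled surface converges to a continuum membrane field. This is a three-dimensional counterpart of the scaling limit found for the long-range chain by Chalhoub, Dario, Faipeur and Le Ny.
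\end{abstract}
\maketitle

\section{Introduction}

\subsection{Models and motivations}

The \emph{Discrete Gaussian model} represents a crystal surface by a height function $\phi:\Z^d\to\Z$ whose energy is the sum of its squared gradients. Impurities can be modelled by coupling the heights to a random field $\lambda\eta$. Without the integer constraint the disordered model is solvable. Its ground state in a box of side $L$ is $\lambda G_L\eta$, where $G_L$ is the Green's function, and it has height of order $L^{(4-d)/2}$ when $d<4$. The basic question is whether the integer-valued surface follows this Gaussian profile.

Chalhoub, Dario, Faipeur and Le Ny \cite{CDFL} showed that it does for the long-range chain with decay exponent $\alpha>3/2$. They compare the two surfaces by an estimate which holds for every realisation of the disorder. For the nearest-neighbour model on $\Z^3$, that estimate bounds the distance between the surfaces by $O(L)$, whereas the profile has height $\sqrt L$. The loss is genuine: Dario, Harel and Peled \cite{DHP} proved that the integer-valued surface is localised at low temperature when $\lambda$ is small. They conjectured that it becomes rough as $\lambda$ increases (see also \cite[Section 9.1]{BGP}).

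This article identifies the large-scale behaviour for large $\lambda$. The roughness exponent is exactly $1/2$, the limit is Gaussian, and the integer constraint survives at most through one constant, an effective stiffness.

\subsection{Framework and results}

Let $\Lambda_L=\{-L,\dots,L\}^3$ and let $(\eta_x)_{x\in\Z^3}$ be independent standard Gaussian variables. For $\phi:\Z^3\to\Z$ vanishing outside $\Lambda_L$, set
\[
\mathcal H^\eta_L(\phi):=\frac12\sum_{\{x,y\}:\,x\sim y}(\phi(x)-\phi(y))^2-\lambda\sum_{x\in\Lambda_L}\eta_x\phi(x).
\]

\begin{definition}[Disordered Gibbs measure]
For $\beta\in(0,\infty)$, the Gibbs measure gives $\phi$ a probability proportional to $\exp(-\beta\mathcal H^\eta_L(\phi))$. For $\beta=\infty$, it is the point mass at the almost surely unique minimiser. We write $\la\cdot\ra$ for its expectation. The symbols $\PP$ and $\E$ refer to the joint law of the disorder and the surface.
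\end{definition}

Let $\cL f(x):=\sum_{y\sim x}(f(x)-f(y))$, and let $G_L$ be the inverse of $\cL$ in $\Lambda_L$ with zero boundary condition.

\begin{theorem}[Comparison with the real-valued ground state]\label{thm:main}
For every $\beta_0>0$ there is $\lambda_0<\infty$ with the following property. For all $\lambda\ge\lambda_0$ and $\beta\in[\beta_0,\infty]$, there are constants $\kappa=\kappa(\lambda,\beta)>0$ and $C=C(\lambda,\beta_0)$ such that, for all $L\ge1$,
\[
\E\Big[\max_{x\in\Lambda_L}\big|\phi(x)-\kappa^{-1}\lambda\,G_L\eta(x)\big|^2\Big]\le C L^{1-1/500}.
\]
Moreover, $|\kappa-1|\le C(\beta_0)\lambda^{-3/100}$.
\end{theorem}

Let $G$ be the Dirichlet Green's function of $-\Delta$ in $[-1,1]^3$. The \emph{membrane field} $\mathcal M$, with Navier boundary condition, is the continuous centred Gaussian field with covariance $\int G(x,z)G(y,z)\,dz$.

\begin{theorem}[Typical height and scaling limit]\label{thm:limit}
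For $\lambda$ and $\beta$ as in Theorem~\ref{thm:main},
\[
\frac1L\,\E[\phi(0)^2]\underset{L\to\infty}{\longrightarrow}\frac{\lambda^2}{\kappa^2}\int_{[-1,1]^3}G(0,z)^2\,dz .
\]
The multilinear interpolation of $L^{-1/2}\phi(L\,\cdot)$ converges in law to $(\lambda/\kappa)\mathcal M$ in $C([-1,1]^3)$.
\end{theorem}

\begin{remark}
We comment on the scope of these statements.
\begin{itemize}
\item Theorem~\ref{thm:main} compares the two surfaces in the same disorder. In particular, thermal fluctuations are negligible at the scale $\sqrt L$.
\item At low temperature, $\E[\phi(0)^2]$ is bounded for small $\lambda$ by \cite[Theorem 5]{DHP}. Theorem~\ref{thm:limit} thus describes the rough side of the transition conjectured there.
\item We expect that $\kappa\ne1$, in contrast with the chain, but do not prove it. The exponents $1/500$ and $3/100$ are not optimised.
\item We do not treat intermediate disorder, weak disorder at high temperature, non-Gaussian disorder, or $d\ge4$.
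\end{itemize}
\end{remark}

\subsection{Related works}

\textit{Integer-valued surfaces.} Without disorder, the three-dimensional model is localised at every temperature \cite{GM}. Cipriani, Dan and Hazra \cite{CDH} recently proved the same for the integer-valued membrane model, so the field $\mathcal M$ does not arise from that more obvious discretisation. The ``invisibility of the integers'' was established for the long-range chain by Garban \cite{Gar} at high temperature without disorder, and in \cite{CDFL} with disorder.

\smallskip
\textit{Disordered surfaces.} The closest results are those of \cite{DHP}. That paper finds the order of the height for real-valued uniformly convex potentials in every dimension, and for the integer-valued model in dimensions one and two. It leaves strong disorder in $d\ge3$ open. Roughening caused by disorder was predicted for related models by Emig and Nattermann \cite{EN}.

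\smallskip
\textit{Methods.} Lemma~\ref{lem:apriori} is the block-shift argument of \cite{CDFL}. Bounding heights through the concentration of shifted energies is an idea used by Dembin, Elboim, Hadas and Peled \cite{DEHP} for real-valued surfaces. Their disorder is invariant under real shifts of the height, a symmetry that is absent here. Our contacts are a version of the approximate viscosity solutions of Caffarelli and Souganidis \cite{CS}, and Lemma~\ref{lem:reg} uses Simon's blow-up method \cite{Si}. The four-term free energy in Section~\ref{sec:local} is modelled on the surface tension of Aizenman and Peled \cite{AP}. Inductions on scales with a running coefficient appear, for example, in \cite{SZ}.

\subsection{Sketch of proof}

At scale $r$, the Gaussian profile has height $\lambda\sqrt r$ and energy $\lambda^2r^2$. We prove by induction on the size of a torus that the surface follows this profile, for a suitable stiffness, up to a small relative error $\theta$. The inductive step has three parts.
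\begin{itemize}
\item \emph{Locality is quadratic in the error} (Section~\ref{sec:local}). Resample the disorder inside a box, and also far away from it. By monotonicity, the two changes of the free energy are additive up to a relative error $\theta^2$.
\item \emph{A local free energy is nearly quadratic} (Section~\ref{sec:fluct}). After its first two Wiener chaoses are removed, the free energy has local fluctuations of relative size $\theta^2$. The second chaos changes the stiffness.
\item \emph{Concentration gains a power} (Section~\ref{sec:improve}). Over $K^3$ boxes these fluctuations add up with a factor $K^{3/2}$, while the natural energy grows by $K^2$. Convexity converts an energy error into a height error by a square root. The new relative error is therefore about $\theta K^{-1/4}$.
\end{itemize}
The inequality $3/2<2$ is where the dimension enters. Rare regions in which the approximation fails are handled by a cruder bound with much higher moments, proved alongside in Section~\ref{sec:coarse}. That bound requires us to consider every tilt, and hence matrix-valued stiffnesses.

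\subsection{Convention for constants}

The constants $C,c$ and $C_0,C_1,\dots$ are absolute. We fix a sufficiently small absolute constant $a>0$ and set
\[
m:=a^{-1},\qquad q:=a^{-3},\qquad s_r:=\lambda\sqrt r,\qquad N_r:=\lambda^2r,\qquad \theta_r:=N_r^{-1/100}.
\]
The notation $X\ls Y$ allows a constant depending on $a$ and $\beta_0$. The notation $X\lx Y$ means $X\ls N^{Ca}Y$, where $N=N_r$ for the scale $r$ under discussion. The threshold $\lambda_0$ is chosen last. Unless stated otherwise, $\beta\in[\beta_0,\infty)$ and $\lambda\ge\lambda_0$.

\section{Notation and preliminary results}

\subsection{Notation}

Let $B_r(x):=x+\{-r,\dots,r\}^3$ and $B_r:=B_r(0)$. Scales are powers of two, and a scale defined by a formula is rounded accordingly. We write $(f,g)$ and $|f|_s$ for the scalar product and the $\ell^s$ norms, and $\|\cdot\|_s$ for the $L^s(\PP)$ norm. For periodic $f$, set $[f]:=\max_{x\ne y}|f(x)-f(y)|/|x-y|^{1/4}$. The letter $\cE$ denotes nonnegative variables, changing from line to line, with $\PP(\cE>t\mid\eta)\le2e^{-t}$.

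For a symmetric matrix $\kappa$ with $|\kappa-I|\le1/10$, let $\cL_\kappa$ be the convolution operator with symbol
\[
\hat\cL_\kappa(k):=\sum_i\kappa_{ii}(2-2\cos k_i)+\sum_{i\ne j}\kappa_{ij}\sin k_i\sin k_j\asymp|k|^2 .
\]
Thus $\cL_I=\cL$, and $\cL_\kappa P=-\tr(\kappa D^2P)$ for quadratic polynomials $P$. Let $\nu_\rho$ be the sixfold convolution of the uniform measure on $B_\rho$, also viewed as an operator. It satisfies $0\le\hat\nu_\rho\le C(1+\rho|k|)^{-6}$ and $1-\hat\nu_\rho\asymp\min(1,\rho^2|k|^2)$.

For $n\ge64$, let $H_n$ be the space of mean-zero functions on $\T_n=(\Z/n\Z)^3$. For $p\in\R^3$, let $p_n$ be a nearest point of $n^{-1}\Z^3$. The \emph{model on $\T_n$ with tilt $p$ and field $h\in H_n$} consists of the functions $\phi:\Z^3\to\Z$, modulo constants, for which $\phi-p_n\cdot x$ is periodic. The energy is $\frac12\sum_{e\subset\T_n}(\nabla\phi(e))^2-(h,\phi-p_n\cdot x)$. Let $F(h)$ be $\beta^{-1}$ times the logarithm of the partition function. It is smooth, convex and invariant under translations of $h$, and $\nabla F=\la\phi-p_n\cdot x\ra$ modulo constants.

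The default field is $h^n:=\lambda(\eta-\bar\eta_n)$, where $\eta$ is restricted to a box of side $n$ and $\bar\eta_n$ is its average there. We set $w^n_\kappa:=\cL_\kappa^{-1}h^n$. Standard estimates on these Gaussian fields are collected in Appendix~\ref{app}.

\subsection{Comparison and deterministic bounds}

A random surface is \emph{Gibbs in $B$ for the field $h$} if, given the disorder and its values off $B$, it follows the Gibbs measure in $B$ with field $h$.

\begin{lemma}[Comparison]\label{lem:comp}
Let $\phi,\hat\phi$ be Gibbs in a finite set $B$ for fields $h,\hat h$. Given the disorder, they can be coupled so that, if $h\le\hat h$ on $B$,
\[
\max_B(\phi-\hat\phi-z\cdot x)\le\max_{\partial B}(\phi-\hat\phi-z\cdot x)\qquad\text{for all }z\in\Z^3 .
\]
\end{lemma}

\begin{proof}
Sample the values off $B$ independently. Then sample the sites of $B$ one at a time from their conditional quantile functions, using the same uniform variables for both surfaces. By the FKG inequality, the outcome is monotone in the boundary values and in the field. The procedure commutes with the addition of an integer-valued affine function.
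\end{proof}

\begin{lemma}[Bounds valid for every field]\label{lem:apriori}
On $\T_n$, let $\psi_0:=\phi-p_n\cdot x-\cL^{-1}h$. For all $b\in H_n$, all $g$ and all $x,y$,
\begin{gather}
(b,\phi-p_n\cdot x)\le F(h+b)-F(h)+\cE/\beta,\label{eq:cheb}\\
|(\cL\la\psi_0\ra,g)|\le\tfrac12|\nabla g|_1,\label{eq:layer}\\
\psi_0(x)-\psi_0(y)\le Cn+\cE/\beta,\qquad|\cL\psi_0(x)|\le C+\cE/\beta.\label{eq:crude}
\end{gather}
\end{lemma}

\begin{proof}
The first bound is the exponential Markov inequality. Adding $\pm\mathbf 1_B$ to $\phi$ changes the energy by $\pm(\cL\psi_0,\mathbf 1_B)+\frac12|\nabla\mathbf 1_B|_1$. This map is a bijection, so by Jensen's inequality the change has nonnegative mean. Integrating over the level sets of $g$ gives \eqref{eq:layer}.

Integrating $\nabla F$ from $h$ to $h+\cL g$ and using \eqref{eq:cheb} and \eqref{eq:layer} yields $(\cL g,\psi_0)\le\frac12|\nabla g|_1+\frac12|\nabla g|_2^2+\cE/\beta$. Take $g=\cL^{-1}(\delta_x-\delta_y)$ and $g=\pm\delta_x$, and use Lemma~\ref{lem:green}.
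\end{proof}

\subsection{Gaussian tools}

We use three classical facts.
\begin{itemize}
\item Pisier's inequality \cite{Pi}: if $\zeta,\zeta'$ are independent copies of a centred Gaussian vector, then $\|f(\zeta)-\E f(\zeta)\|_s\le\frac\pi2\|Df(\zeta)[\zeta']\|_s$. For standard $\zeta$ and $s\le2q$, the right side is $\ls\|\,|\nabla f|_2\|_s$.
\item The projection $\Pi_{\le2}$ onto the chaoses of order at most two is bounded on $L^s$ for $1<s<\infty$. It commutes with conditional expectations given Gaussian subspaces \cite{Ja}.
\item Nelson's inequality \cite{Ja}: if jointly Gaussian vectors $\Gamma,\Gamma'$ have maximal correlation at most $m^{-1/2}$, then $\|\E[f(\Gamma)\mid\Gamma']\|_m\le\|f(\Gamma)\|_2$.
\end{itemize}

\begin{lemma}[Perturbing the disorder]\label{lem:shift}
Let $\eta$ be a standard Gaussian vector, and let $\zeta$ be jointly Gaussian with $\eta$. If $\E|\zeta-\E\zeta|_2^2$ is small enough in terms of $a$, then the density of $\eta+\zeta$ with respect to the law of $\eta$ has $L^s$ norm at most $2\exp(Cs|\E\zeta|_2^2)$ for $2\le s\le1+m$.

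Suppose also that $|\E\zeta|_2\ls1$. Let $X$ be a function of the disorder and the surface, with $\|X\|_s\le\alpha$ and $\|X\|_{2s}\le N^C\alpha$ for some $s\ge1$. Then $\|X\|_s\lx\alpha$ when the disorder is $\eta+\zeta$.
\end{lemma}

\begin{proof}
Write $\varepsilon=\E|\zeta-\E\zeta|_2^2$. The covariance of $\eta+\zeta$ differs from $I$ by at most $2\sqrt\varepsilon+\varepsilon$ in Hilbert--Schmidt norm. In an eigenbasis the density is a product. The density of $\mathcal N(\mu,1+\sigma)$ with respect to $\mathcal N(0,1)$ has $s$-th moment at most $\exp(Cs^2(\mu^2+\sigma^2))$ when $s|\sigma|\le c$. This proves the first claim. The second follows from H\"older's inequality and the interpolation bound $\|X\|_{s(1+a)}\le N^{Ca}\alpha$.
\end{proof}

Let $\zeta$ be a centred Gaussian vector with covariance $\Sigma$, where $\frac12I\le\Sigma\le I$. Let $f$ be a function of $\zeta$, and possibly of further independent variables. For $0\le T\le\Sigma$, decompose $\zeta=\zeta_0+\xi$ into independent parts, with $\xi$ of covariance $T$. With $\xi'$ an independent copy of $\xi$, set
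\[
\cD_f(T):=\|f(\zeta_0+\xi)-f(\zeta_0+\xi')\|_{m/2}.
\]
Up to a factor two, this equals $\|f-\E_\xi f\|_{m/2}$.

\begin{lemma}[Resampling]\label{lem:resample}
Suppose that $0\le T,T_i\le\Sigma$, that $T\le C\sum_iT_i$ and that $\sum_iT_i\le CI$. Then $\cD_f(T)\ls(\sum_i\cD_f(T_i)^2)^{1/2}$.
\end{lemma}

\begin{proof}
If $T\le T'$, then $\cD_f(T)\le2\cD_f(T')$, by comparing both values of $f$ with the average over the larger component. Resampling independent components one after another shows that $\cD_f$ is subadditive. Hence $\cD_f(T)\ls\cD_f(\sum_icT_i)$, with $c$ so small that $\sum_icT_i\le\frac12I$. Now reveal independent components with covariances $cT_i$ one at a time. The martingale increments have norm at most $\cD_f(cT_i)$, and Burkholder's inequality concludes.
\end{proof}

\subsection{Contacts and regularity}

\begin{definition}[Contact]
A function $f$ has an \emph{$A$-contact of size $\tau$ at $(y,r)$} if there is a quadratic polynomial $P$ with
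\[
r^2\cL P\ge\tau\qquad\text{and}\qquad r^2|D^2P|\le A\tau,
\]
such that $f-P$ or $-f-P$ attains its maximum over $B_r(y)$ at $y$. For $r\ge2$, let $X^A_f(x,r)$ be the supremum of the sizes of contacts at $(y,r)$ with $y\in B_r(x)$, or zero if there is none. Set $X^A_f(x,1):=\max_{B_1(x)}|\cL f|$.
\end{definition}

Evaluating $f-P$ at the neighbours of $y$ and at $y\pm re_i$ shows that every contact satisfies
\begin{equation}\label{eq:contact}
\tau\le r^2|\cL f(y)|,\qquad\tau\le C\osc_{B_r(y)}f,\qquad r|\nabla P(y)|\le CA\osc_{B_r(y)}f .
\end{equation}
The two signs in the definition are symmetric, and we always argue with the first.

\begin{lemma}[Regularity]\label{lem:reg}
There is an absolute constant $A$ such that every function $f$ on $\T_n$ satisfies
\begin{equation}\label{eq:holder}
[f]\le C\max_{x,\ r\le n/64}r^{-1/4}X^A_f(x,r).
\end{equation}
Let $f$ be random, $s\ge100$ and $\gamma\in[0.4,0.6]$. If $\|X^A_f(x,r)\|_s\le Hr^\gamma$ for all $x$ and $r\le n/64$, then
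\begin{equation}\label{eq:moment}
\|\osc_{B_r(x)}f\|_s\le CHr^\gamma\quad\text{for all $x$ and $r$},\qquad\|[f]\|_s\le CHn^{\gamma-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
For $x_0\in\Z^3$ and $r_0\ge1$, let $\omega(x,r):=r^{1/4}(r_0+r+|x-x_0|)^{1/2}$. We claim that, for some absolute $A$,
\begin{equation}\label{eq:weighted}
\mathcal N:=\sup_{x\in\Z^3,\,r}\frac{\osc_{B_r(x)}f}{\omega(x,r)}\le A\sup_{x\in\Z^3,\ r\le n/64}\frac{X^A_f(x,r)}{\omega(x,r)} .
\end{equation}
Suppose that this fails along a sequence with $A=A_j\to\infty$. Choose $(x_j,r_j)$, with $r_j$ at most the period, realising half of $\mathcal N_j$. Set
\[
g_j(z):=\frac{f_j(x_j+r_jz)-f_j(x_j)}{\mathcal N_j\,\omega(x_j,r_j)} .
\]
The oscillation of $g_j$ on the unit cube is at least $1/2$. On the cube of radius $t\ge1/r_j$ about $z$, it is at most $Ct^{1/4}(1+t+|z|)^{1/2}$. Along a subsequence, $g_j$ therefore converges locally uniformly to a nonconstant function $g=O(1+|z|^{3/4})$.

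If $r_j$ stays bounded, the terms with $r=1$ in \eqref{eq:weighted} show that $g$ is discrete harmonic, contradicting Liouville's theorem. If $r_j\to\infty$, then $g$ is continuous on $\R^3$ and, again by Liouville's theorem, is not harmonic. Up to a sign, $g-P$ then has a strict local maximum for some quadratic $P$ with $\Delta P<0$. For large $j$, this gives an $A_j$-contact of $f_j$ near $x_j$. Its radius is a small fixed multiple of $r_j$, and its size is a fixed multiple of $\mathcal N_j\omega(x_j,r_j)$. This contradicts the failure of \eqref{eq:weighted}.

Taking $r_0=n$ gives \eqref{eq:holder}. For \eqref{eq:moment}, it suffices to let $x$ range over $r\Z^3$ on the right of \eqref{eq:weighted}. The maximum over $|x-x_0|\le D$ then costs a factor $C(D/r)^{3/s}$ in $L^s$. The sum over dyadic $r$ and $D\ge\max(r,r_0)$ converges, because $1/4+3/s<\gamma<3/4$.
\end{proof}

From now on $A$ is this constant, and $X_f:=X_f^A$.

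\section{Scaling limit of the surface}

The following estimate on tori is the heart of the article. In this section we deduce the theorems from it. Its proof occupies Sections~\ref{sec:coarse}--\ref{sec:improve}.

\begin{proposition}[Approximation on tori]\label{prop:torus}
For every $p\in\R^3$ there are symmetric matrices $\kappa_n=\kappa_n(p)$, equal to $I$ for $n\le\lambda$ and scalar if $p=0$, such that $|\kappa_{2n}-\kappa_n|\ls\theta_n$ and the model on $\T_n$ with tilt $p$ satisfies
\begin{equation}\tag{$\mathrm H_n$}
\big\|\osc\big(\phi-p_n\cdot x-w^n_{\kappa_n}\big)\big\|_m\le\theta_ns_n .
\end{equation}
\end{proposition}

For $n\le\lambda$, the estimate $(\mathrm H_n)$ follows from \eqref{eq:crude}. The bound on the increments gives $|\kappa_n-I|\ls\lambda^{-3/100}$.

\subsection{Barriers}

The estimate $(\mathrm H_n)$ supplies surfaces to which other systems can be compared. Let $A_1$ be a large power of two, depending on $a$.

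\begin{lemma}[Barriers]\label{lem:barrier}
Assume $(\mathrm H_n)$ for the tilt $p$. Let $r\le n/A_1$ and $H:=(\theta_n+|\kappa-\kappa_n|)s_n$. Let $u=w^R_\kappa$ with $R\ge n$. Alternatively, for scalar $\kappa$, let $u=\kappa^{-1}\lambda G_{L'}\eta$, with $y\in\Lambda_{L'}$ at distance at least $n/2$ from the boundary. Let $Q$ be a quadratic polynomial with $r|\nabla Q(y)|+r^2|D^2Q|\le ts_r$.

Then there is a surface $\hat\phi$, Gibbs in $B_r(y)$ for the field $\cL_\kappa(u+Q)$, such that $\err:=\osc_{B_r(y)}(\hat\phi-p\cdot x-u-Q)$ satisfies
\[
\|\err\|_m\lx H\quad\text{if }t\le1,\qquad\PP(\err>z)\ls e^{Ct^2}(H/z)^{m/2}\quad\text{for all $t$ and $z$}.
\]
\end{lemma}

\begin{proof}
Build $\T_n$ from the box of side $n$ centred at $y$. Set $u_0:=u-w^n_\kappa+(p-p_n)\cdot x+Q$. Let $\chi$ be a smooth cutoff equal to one on $B_{2r}(y)$ and supported in $B_{4r}(y)$. Define
\begin{equation}\label{eq:Gamma}
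\zeta:=\lambda^{-1}\cL_\kappa\big(\chi(u_0-u_0(y))\big),\qquad\Gamma:=h^n/\lambda+\zeta .
\end{equation}
Near $y$, the function $\cL_\kappa(u-w_\kappa^n)$ is a constant of variance at most $C\lambda^2n^{-3}$. With Lemma~\ref{lem:green}(3), this gives $\E|\zeta-\E\zeta|_2^2\le Cr/n\le C/A_1$. Also $|\E\zeta|_2\le C(t+1)$.

Let $\hat\phi$ be the surface on $\T_n$ with tilt $p$ and field $\lambda\Gamma$. On $B_r(y)$ this field equals $\cL_\kappa(u+Q)$, and
\[
\err\le\osc\big(\hat\phi-p_n\cdot x-\lambda\cL_\kappa^{-1}\Gamma\big).
\]
If $\zeta$ were zero, the right side would have $L^m$ norm $\ls H$, by $(\mathrm H_n)$ and Lemma~\ref{lem:green}(2). Its $L^{2m}$ norm would be at most $N_n^C$, by \eqref{eq:crude}. The second part of Lemma~\ref{lem:shift} gives the first bound. Its first part and the Cauchy--Schwarz inequality give the other.
\end{proof}

\begin{lemma}[Comparing stiffnesses]\label{lem:stiff}
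Let $n\ge A_1$. If $(\mathrm H_n)$ holds with a matrix $\kappa$, and $(\mathrm H_{2n})$ holds with $\kappa'$ for the same tilt, then $|\kappa-\kappa'|\ls\theta_n$.
\end{lemma}

\begin{proof}
Let $d:=|\kappa-\kappa'|>0$ be the Hilbert--Schmidt norm and $r:=n/A_1$. Set
\[
Q:=\frac{ts_r}{2r^2d}\,x\cdot(\kappa-\kappa')x,\qquad Q':=Q+\frac{ts_rd}{2r^2\tr\kappa'}\,|x|^2 .
\]
Then $\cL_\kappa Q=\cL_{\kappa'}Q'$. The barriers for $w^{2n}_\kappa+Q$ and $w^{2n}_{\kappa'}+Q'$ are therefore Gibbs in $B_r$ for the same field. Lemma~\ref{lem:comp} in $B_{r-1}$ gives
\[
c\,ts_rd\le\osc_{B_r}(w^{2n}_\kappa-w^{2n}_{\kappa'})+\err+\err'.
\]
With probability at least $1/2$, the first term on the right is at most $Cs_rd$. Fix an absolute $t$ with $ct\ge2C$. With probability at least $3/4$, the other two terms are $\ls\theta_ns_n$.
\end{proof}

\subsection{Proof of the theorems}

In this subsection, constants may also depend on $\lambda$.

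\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\beta<\infty$, and let $\kappa$ be the scalar limit of $\kappa_n(0)$, so that $|\kappa-\kappa_n|\ls\theta_n$. For large $L$, set
\[
n:=L^{1-1/400},\qquad r:=n/A_1,\qquad t:=L^{1/2-1/400},\qquad u:=\kappa^{-1}\lambda G_{L+n}\eta .
\]
Suppose that the maximum of $\phi-u+2t|x|^2/L^2$ over $\Lambda_L$ is attained at $y$ and exceeds the maximum over $\partial\Lambda_L$ by at least $t$. Let $Q:=t(|x-y|^2-2|x|^2)/L^2$, so that $\cL Q>0$. The value of $\phi-u-Q$ at $y$ exceeds its values on the boundary of $B_{r-1}(y)\cap\Lambda_L$ by at least $tr^2/L^2$.

Compare $\phi$ with the barrier for $u+Q$, using Lemma~\ref{lem:comp}. This forces $\err\ge tr^2/L^2$. Since $\|\err\|_m\lx n^{0.49}$, Markov's inequality and a union bound over $y$ show that the event has probability $\ls L^{3-m/400}$. The same holds for $u-\phi$. Off these events,
\[
\max_{\Lambda_L}|\phi-u|\le\max_{\partial\Lambda_L}|u|+Ct .
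\]
The function $u-\kappa^{-1}\lambda G_L\eta$ is harmonic in $\Lambda_L$, so it is also bounded by $\max_{\partial\Lambda_L}|u|$. By Lemma~\ref{lem:green}(3), this maximum has $L^2$ norm $\ls\sqrt{n\log L}\ls L^{0.499}$.

The proof of Lemma~\ref{lem:apriori} applies in $\Lambda_L$ and bounds the $L^4$ norm of $\max|\phi|$ by $L^C$. The exceptional events are therefore negligible. All constants are uniform in $\beta\ge\beta_0$. The case $\beta=\infty$ follows by letting $\beta\to\infty$ along a sequence on which $\kappa(\lambda,\beta)$ converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Theorem~\ref{thm:main}, it suffices to treat the Gaussian field $L^{-1/2}G_L\eta(L\,\cdot)$. Expand its covariance in the sine basis indexed by $k\in\{1,2,\dots\}^3$. Each term converges to the corresponding term for $\mathcal M$ and is bounded by $C|k|^{-4}$, which is summable. Tightness follows from Lemma~\ref{lem:green}(3) and Kolmogorov's criterion.
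\end{proof}

\section{A coarse bound with high moments}\label{sec:coarse}

We first show that the surface is never much rougher than the Gaussian profile. The statement carried through the induction is the following.

\smallskip
\noindent$(\mathrm C_r)$\quad For every $R\ge64r$, every tilt, and every field $h$ on $\T_R$ that is the sum of $h^R$ and a deterministic function,
\[
U:=\Big(X^{2A}_\phi(x,r)-100r^2\max_{B_{2r}(x)}|h-\lambda\eta|\Big)_+\quad\text{satisfies}\quad\|U\|_q\le s_rN_r^a .
\]

\begin{proposition}\label{prop:coarse}
If $(\mathrm C_{r'})$ and Proposition~\ref{prop:torus} hold at all scales $r'\le r/4$, then $(\mathrm C_r)$ holds.
\end{proposition}

The main step is the construction of barriers with large curvature. We use the hypotheses of the proposition, and write $n:=16r$ and $N:=N_n$.

\begin{lemma}\label{lem:large}
Let $r>N_r^{a/3}$ and $\tau\ge s_rN_r^a/4$. Let $v$ be a deterministic function on $\T_n$ with $|\nabla^jv|_\infty\le C_0\tau n^{-j}$ for $j=1,2,3$. For any tilt and the field $h^n+\cL v$, the function $\psi:=\phi-p_n\cdot x-v$ satisfies
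\[
\|(\osc\psi-\tau/50)_+\|_q\ls s_nN^{a-a/32}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:coarse}]
Write $X=X_\phi^{2A}(x,r)$. By \eqref{eq:contact} and \eqref{eq:crude}, $\|X\mathbf 1_{\{U>0\}}\|_{2q}\ls\lambda r^{2+3/q}$. This proves $(\mathrm C_r)$ when $r\le N_r^{a/3}$. It also shows that values $X>N^6$ contribute $\ls1$ to $\|U\|_q$.

Fix a dyadic $\tau\in[s_rN_r^a/4,N^6]$, and suppose that $U>0$ and $\tau<X\le2\tau$. Take a contact at $(y,r)$, with polynomial $P$, of size larger than $\tau$. Approximate $P+\tau|\cdot-y|^2/(20r^2)$ by a quadratic $Q$ whose slope at $x$ lies in $n^{-1}\Z^3$ and whose Hessian lies in a fixed finite set times $\tau/r^2$. We can arrange that $\cL Q\ge0.6\,\tau/r^2$, and that $\phi-Q$ at $y$ exceeds its values on $\partial B_{r-1}(y)$ by $\tau/25$.

Build $\T_n$ from the box centred at $x$. Let $v$ be the quadratic part of $Q$, times a cutoff equal to one on $B_{3r}(x)$. Let $\hat\phi$ be the surface of Lemma~\ref{lem:large} whose tilt is the slope of $Q$ modulo $\Z^3$. If $\lambda|\bar\eta_n|r^2\le\tau/2$, its field dominates $h$ on $B_{2r}(x)$. Lemma~\ref{lem:comp} then forces $\osc(\hat\phi-p_n\cdot x-v)\ge\tau/25$.

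There are at most $N^C$ choices of $y$, of the Hessian, and of the slope modulo $\Z^3$. Hence
\[
\PP(U>0,\ \tau<X\le2\tau)\ls N^C\big(s_nN^{a-a/32}/\tau\big)^q .
\]
Summing over $\tau$ shows that $\|U\|_q-\frac12s_rN_r^a\ls s_rN^{a-a/32+C/q}$. This gives $(\mathrm C_r)$, since $q=a^{-3}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
If $\tau\ge C_3n$ for a large $C_3$, the claim follows from \eqref{eq:crude} and Lemma~\ref{lem:green}(2). We therefore assume $\tau<C_3n$.

\smallskip
\underline{Step 1: a bound of order $\tau$.} Expand $v$ to first order. A contact of $\psi$ at scale $r'$ whose size exceeds $C\tau(r'/n)^2$ yields a $2A$-contact of $\phi$ of comparable size. By $(\mathrm C_{r'})$, for $r'\le n/64$,
\begin{equation}\label{eq:step1}
X_\psi(x,r')\le C\tau(r'/n)^2+\Xi(x,r'),\qquad\|\Xi(x,r')\|_q\le Cs_{r'}N^a .
\end{equation}
By \eqref{eq:holder},
\begin{equation}\label{eq:step1b}
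n^{1/4}[\psi]\le C\tau+\Xi,\qquad\|\Xi\|_q\le Cs_nN^a\le C\tau .
\end{equation}

\underline{Step 2: for any absolute $\delta>0$, we have $\E\osc\psi\le\delta\tau$.} By \eqref{eq:moment}, it is enough to show that $\|X_\psi(x,r')\|_{100}\le c\delta\tau(r'/n)^{0.4}$. The bound \eqref{eq:step1} gives $\|X_\psi(x,r')\|_{200}\le C\tau(r'/n)^{1/2}$, which settles all $r'\le c(\delta)n$. For the remaining scales, it reduces the claim to the following: for each absolute $\delta'>0$, the probability of a contact with size in $(\delta'\tau,\tau/\delta']$ tends to zero uniformly as $\lambda\to\infty$.

For a large constant $C_2$, choose a scale $r_1$ with
\[
\vartheta:=\tau(r_1/n)^2\asymp C_2\sqrt{\log N}\,s_{r_1}.
\]
The bounds on $\tau$ give $r_1\le nN^{-a/2}$ and $N_{r_1}\ge N^{2/3}$.

Given such a contact at $(y,r')$ with polynomial $P$, take the second-order Taylor polynomial at $y$ of $p_n\cdot x+v+P+\delta'\tau|x-y|^2/(20r'^2)$. Round its slope to $n^{-1}\Z^3$ and its Hessian to a fixed finite set times $\tau/n^2$, and call the result $Q$. On $B_{r_1}(y)$ the Taylor error is at most $C\vartheta r_1/n$. We can thus arrange that
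\[
|D^2Q|\le C_1\tau/n^2,\qquad\cL Q-\cL v\ge\delta'\tau/(2n^2)\quad\text{on }B_{r_1}(y),
\]
and that $\phi-Q$ at $y$ exceeds its values on $\partial B_{r_1-1}(y)$ by $\delta'\vartheta/40$.

Let $p'$ be the slope of $Q$ at $y$ modulo $\Z^3$, and let $\kappa:=\kappa_{A_1r_1}(p')$. For large $\lambda$ we have $\cL_\kappa Q\ge\cL v$ on $B_{r_1}(y)$. Apply Lemma~\ref{lem:barrier} to the tilt $p'$, the field $u=w^n_\kappa$ and the quadratic part of $Q$. By Lemma~\ref{lem:comp},
\[
\err+\osc_{B_{r_1}(y)}w^n_\kappa\ge\delta'\vartheta/40 .
\]
A union bound over $y$, $p'$ and the Hessian bounds the probability of a contact by a constant, depending on $a$ and $\beta_0$, times
\[
N^C\Big(N^{-c(\delta'C_2)^2}+N^{C(C_1C_2)^2}N^{-m/300}\Big).
\]
The constants in the exponents, $C_1$ included, are absolute. Choose first $C_2$ large and then $a$ small.

\smallskip
\underline{Step 3: concentration.} Let $\rho:=nN^{-a/8}$. For two points $y,y'$, set
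\[
b:=\nu_\rho(\cdot-y)-\nu_\rho(\cdot-y'),\qquad g:=\cL^{-1}b,\qquad\sigma:=\delta\tau n(\rho/n)^4 .
\]
In Fourier variables, $|\nabla^jg|_\infty\le C\rho^{-1-j}$ for $j\le3$. Steps 1 and 2 therefore apply to $v+\sigma'g$ for all $\sigma'\in[0,\sigma]$, with a larger $C_0$. With $h=h^n+\cL v$, let
\[
\Upsilon:=F(h+\sigma b)-F(h)-\sigma(b,v).
\]
Integrating $\nabla F$ and using Step 2 gives $\E\Upsilon\le C\sigma\delta\tau$. The gradient of $\Upsilon$ in $\eta$ is $\lambda$ times the difference of two mean surfaces. Pisier's inequality and \eqref{eq:step1b} give $\|\Upsilon-\E\Upsilon\|_q\ls\lambda n^{3/2}\tau$. By \eqref{eq:cheb},
\[
\|((b,\psi)-C\delta\tau)_+\|_q\ls\lambda n^{3/2}\tau/\sigma\ls s_nN^{a/2}.
\]
Maximising over $y,y'$ costs a factor $n^{6/q}$ and controls $\osc(\nu_\rho\psi)$. Finally, $|\psi-\nu_\rho\psi|_\infty\le CN^{-a/32}(\tau+\Xi)$ by \eqref{eq:step1b}. Taking $\delta$ small completes the proof.
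\end{proof}

\section{Locality of the free energy}\label{sec:local}

In this section and the next two, we fix $R>\lambda$ and a tilt $p$. We assume that Proposition~\ref{prop:torus} holds up to scale $R/2$. By Proposition~\ref{prop:coarse}, $(\mathrm C_r)$ then holds for all $r\le R/64$. We work on $\T_R$ and write
\[
\kappa:=\kappa_{R/2}(p),\qquad w:=w^R_\kappa,\qquad\psi:=\phi-p_R\cdot x-w .
\]
We regard $F$ as a function of the standard Gaussian vector $h^R/\lambda\in H_R$, which we again call $\eta$. From $(\mathrm C_r)$, \eqref{eq:moment} and Lemma~\ref{lem:green}(2),
\begin{equation}\label{eq:coarse}
\|\osc_{B_r(x)}\psi\|_q\ls s_rN_r^a\qquad\text{for all }r\le R .
\end{equation}

\subsection{Heights at intermediate scales}

\begin{lemma}\label{lem:cover}
Let $N\ge N_r$, $\tau\ge1$ and $1\le r'\le rN^{-5a}$. Let $\mathcal G:=\{\osc_{B_{2r}(x)}\psi\le s_rN^{2a}\}$. The event $\mathcal G\cap\{X_\psi(x,r)>\tau\}$ is covered by at most $N^C$ events. Each of them has conditional probability, given the disorder, at most that of
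\[
\{\err\ge\tau(r'/r)^2/40\}
\]
for a barrier at scale $r'$, built on $\T_{A_1r'}$, with $\|\err\|_m\lx\theta_{r'}s_{r'}$. Moreover, $\|X_\psi(x,r)\mathbf 1_{\mathcal G^c}\|_m\ls s_rN^{-10}$.
\end{lemma}

\begin{proof}
Take a contact of size $\tau'>\tau$ at $(y,r)$, and add $\tau'|\cdot-y|^2/(20r^2)$ to its polynomial. Round the coefficients to a grid of mesh $N^{-C}$, and call the result $Q$. Since $\kappa$ is close to $I$, we have $\cL_\kappa Q>0$. The value of $\psi-Q$ at $y$ exceeds its values on $\partial B_{r'-1}(y)$ by $\tau(r'/r)^2/40$.

On $\mathcal G$, the bounds \eqref{eq:contact} give $r'|\nabla Q(y)|+r'^2|D^2Q|\le CN^{-a/2}s_{r'}$. There are thus at most $N^C$ possible pairs $(y,Q)$. For each, apply Lemma~\ref{lem:barrier} with $t=1$ to $Q+(p_R-p)\cdot x$, and then Lemma~\ref{lem:comp}. Here $|\kappa-\kappa_n|\ls\theta_n$ by the induction hypothesis. The last claim follows from \eqref{eq:contact} and \eqref{eq:coarse}, since $q/m=a^{-2}$.
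\end{proof}

\begin{proposition}\label{prop:height}
For all $r\le R/64$, $\|X_\psi(x,r)\|_m\lx\theta_rs_r$. Consequently,
\[
\|\osc_{B_r(x)}\psi\|_m\lx\theta_rs_r\quad\text{for all }r\le R,\qquad R^{1/4}\|[\psi]\|_m\lx\theta_Rs_R .
\]
\end{proposition}

\begin{proof}
Let $N=N_r$. If $r>N^{10a}$, apply Lemma~\ref{lem:cover} with $r'=rN^{-5a}$ and sum over dyadic $\tau\le Cs_rN^{2a}$. The union bound costs $N^{C/m}=N^{Ca}$. If $r\le N^{10a}$, use \eqref{eq:contact} and $\cL\psi=\cL\psi_0+(\cL_\kappa-\cL)w$, whose norm at each site is $\ls\lambda^{0.97}\le\theta_rs_r$. The consequences follow from \eqref{eq:moment}.
\end{proof}

\subsection{Interaction between distant regions}

For $S\subset\T_R$, let $V_S:=\{\cL_\kappa g:g=0\text{ off }S\}$. Let $P_S$ be the orthogonal projection onto $V_S$, and let $\sE_S$ denote the average over the component $P_S\eta$. Resampling this component changes $w$ only on $S$, up to an additive constant. The spaces $V_{B_r}$ and $V_{B_{20r}^c}$ are orthogonal. Define
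\[
\cI(r):=\big\|(1-\sE_{B_r})(1-\sE_{B^c_{20r}})F\big\|_{m/2}.
\]

\begin{proposition}[Locality]\label{prop:local}
There is an absolute constant $r_*$ such that $\cI(r)\lx\lambda^2r^2\theta_r^2$ for all integers $r_*\le r\le R/100$.
\end{proposition}

\begin{proof}
For $i,j\in\{0,1\}$, obtain $\eta_{ij}$ from $\eta$ by resampling the inner component if $i=1$ and the outer component if $j=1$. It suffices to bound $\Delta F:=F_{00}+F_{11}-F_{01}-F_{10}$.

Split the torus into the ball $\{|x|_2\le3r\}$, the annulus $\mathcal A:=\{3r<|x|_2<9r\}$ and the exterior. The four fields agree on $\mathcal A$. In the ball they depend only on $i$, and in the exterior only on $j$. Normalise $\phi$ to vanish at a point $x_0$ of the outer boundary of $\mathcal A$. Let $\bar w$ be $p_R\cdot x+w$ minus its value at $x_0$. On $\partial\mathcal A$ it is the same for all four disorders.

\smallskip
\underline{Step 1: the flux through the annulus.} Let $W(\xi,\zeta)$ be $-\beta^{-1}$ times the logarithm of the partition function of $\mathcal A$, with inner boundary values $\xi$ and outer boundary values $\zeta$. Marginals of log-supermodular weights are log-supermodular \cite{KR}, so $W$ is submodular. Set
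\[
\cJ(\xi,\zeta):=W(\xi+1,\zeta)-W(\xi,\zeta).
\]
Adding one to both $\xi$ and $\zeta$ changes $W$ by a constant, and so leaves $\cJ$ unchanged. With submodularity, this shows that $\cJ$ is nondecreasing in $\xi$ and nonincreasing in $\zeta$. By the FKG inequality, it is also nonincreasing in the field on $\mathcal A$.

Consider a Gibbs measure whose field has sum $\mathsf q$ over the ball. Raising or lowering the whole ball by one is a bijection, so
\[
\big\la e^{-\beta(\cJ(\xi,\zeta)-\mathsf q)}\big\ra=\big\la e^{\beta(\cJ(\xi-1,\zeta)-\mathsf q)}\big\ra=1 .
\]
Each of the inequalities
\begin{equation}\label{eq:flux}
\cJ(\xi,\zeta)\ge\mathsf q-2/\beta,\qquad\cJ(\xi-1,\zeta)\le\mathsf q+2/\beta
\end{equation}
therefore holds with probability at least $1-e^{-2}$.

\smallskip
\underline{Step 2: the flux is nearly constant.} Let $g(x)=g_0(x/r)$, where $g_0$ is smooth, supported in $\{|x|_2\le11\}$, and equal to $|x|_2^{-2}$ for $2\le|x|_2\le10$. Then $\cL_\kappa g\le0$ on $\mathcal A$. We have $g\ge1/9$ on the inner boundary and $g\le1/81$ on the outer one.

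Let $H$ be $2+2\sum\la\osc_{B_{10r}}\psi\ra$. The sum runs over the four disorders $\eta_{ij}$ and over the disorders $\eta\pm t\cL_\kappa g/\lambda$ for dyadic $t\in[1,s_r]$. These shifts have bounded $\ell^2$ norm. Proposition~\ref{prop:height}, \eqref{eq:coarse} and Lemma~\ref{lem:shift} give $\|H\|_m\lx\theta_rs_r$.

Assume that $200H\le s_r$, and choose a dyadic $t\in[100H,200H]$. Let $(\xi_0,\zeta_0)$ be the restriction of $\lfloor\bar w-H\rfloor$ to $\partial\mathcal A$, let $d:=\lceil2H\rceil+1$, and set
\[
\mathcal O:=\{\xi_0\le\xi\le\xi_0+d\}\times\{\zeta_0\le\zeta\le\zeta_0+d\}.
\]
By Markov's inequality, $\mathcal O$ has probability at least $1/2$ under each of the four Gibbs measures.

Under the field $\lambda\eta+t\cL_\kappa g$, some configuration $(\xi^+,\zeta^+)$ satisfies both $\osc_{\partial\mathcal A}(\phi-\bar w-tg)\le H$ and the second inequality in \eqref{eq:flux}. For it, $\min(\xi^+-\bar w)-\max(\zeta^+-\bar w)\ge8H$. Hence there is an integer $l$ with $\xi\le\xi^+-1+l$ and $\zeta\ge\zeta^++l$ throughout $\mathcal O$. This field is smaller than $\lambda\eta$ on $\mathcal A$, and its sum over the ball differs from the original sum $\mathsf q$ by at most $Ctr$. The monotonicity of $\cJ$ gives $\cJ\le\mathsf q+Ctr+2/\beta$ on $\mathcal O$. The field $\lambda\eta-t\cL_\kappa g$ gives the matching lower bound. Thus $\osc_{\mathcal O}\cJ\ls Hr$.

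\smallskip
\underline{Step 3: factorisation.} By submodularity, the absolute value of
\[
W(\xi,\zeta)-W(\xi_0,\zeta)-W(\xi,\zeta_0)+W(\xi_0,\zeta_0)
\]
is largest on $\mathcal O$ at the top corner. There it equals
\[
\sum_{l=0}^{d-1}\big(\cJ(\xi_0+l,\zeta_0)-\cJ(\xi_0+l,\zeta_0+d)\big)\ls H^2r .
\]
Restricting the four partition functions to $\mathcal O$ changes each by a factor at most two. Each restricted sum is a product of a factor depending on $i$ and a factor depending on $j$, up to an error $\ls H^2r$ in the free energy. Hence $|\Delta F|\ls H^2r$ on $\{200H\le s_r\}$.

The complementary event has probability at most $(N_r^{Ca}\theta_r)^m$. Subtracting $\frac12(w,\cL_\kappa w)$ from $F$ does not change $\Delta F$, and the gradient of the difference is $\lambda\la\psi\ra$. Pisier's inequality along $V_{B_r}$ and \eqref{eq:coarse} give $\|\Delta F\|_q\ls\lambda r^{3/2}s_rN_r^a=\lambda^2r^2N_r^a$. By H\"older's inequality, this event also contributes $\lx\lambda^2r^2\theta_r^2$.
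\end{proof}

\section{Fluctuations of the free energy}\label{sec:fluct}

We now turn locality into a bound on the non-quadratic part of the free energy. In this section $\|\cdot\|$ means $\|\cdot\|_{m/2}$. Set
\[
f:=F-\Pi_{\le2}F,\qquad Y(r):=\|f-\sE_{B_r}f\|,\qquad T_\varrho:=(1-\nu_\varrho^2)^2 .
\]
The symbol of $T_\varrho$ is comparable to $\min(1,\varrho^4|k|^4)$, and $\nu_\varrho^2\le1-T_\varrho\le2\nu_\varrho^2$. The bound of Proposition~\ref{prop:local} also holds with $f$ in place of $F$, and in this section $\cI$ refers to $f$.

\begin{proposition}\label{prop:fluct}
For $r\le R/10^4$ we have $Y(r)\lx\lambda^2r^2\theta_r^2$. For $\ell\le R/10^5$ we have $\cD_f(T_\ell)\lx(R/\ell)^{3/2}\lambda^2\ell^2\theta_\ell^2$.
\end{proposition}

We use three scales $r$, $\varrho=r/M'$ and $\rho=r/M$, where $1\ll M'\ll M$ are constants. Implicit constants will not depend on $M$ or $M'$.

\subsection{Smoothing by the short wavelengths}

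Write $\eta=\xi+\mathsf y$ as a sum of independent Gaussian vectors with covariances $T_\varrho$ and $1-T_\varrho$. For a function $u$ of $\eta$, let $\bar u(\mathsf y):=\E_\xi u(\xi+\mathsf y)$. Let $D_g$ be the derivative in the direction $\cL_\kappa g/\lambda$. Gaussian integration by parts in $\xi$ gives
\begin{equation}\label{eq:ibp}
\|D_{g_1}D_{g_2}D_{g_3}\bar u(\mathsf y)\|\ls\|u\|\prod_{j=1}^3|g_j|_\dagger,\qquad|g|_\dagger:=\lambda^{-1}\Big(|\nabla^2g|_2+\varrho^{-2}\inf_{t\in\R}|g-t|_2\Big),
\end{equation}
because $|T_\varrho^{-1/2}\cL_\kappa g|_2\ls\lambda|g|_\dagger$.

\begin{lemma}\label{lem:cubic}
Let $g_1,g_2,g_3$ be supported in $B_{80r}$, with $\rho|\nabla g_j|_\infty+\rho^2|\nabla^2g_j|_\infty\le s_\rho$. Then $\cT(g_1,g_2,g_3):=D_{g_1}D_{g_2}D_{g_3}\bar f(\mathsf y)$ satisfies
\[
\|\cT(g_1,g_2,g_3)\|\ls M^3Y(2\rho)+M^C\big(\cI(2\rho)+\cI(80r)\big).
\]
\end{lemma}

\begin{proof}
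Suppose that one argument of $\cT$ is supported in a box $B$ of radius $t$. We may then replace $f$ by $f-\sE_Bf$, and use \eqref{eq:ibp} with $Y(t)$ in place of $\|u\|$. If a second argument vanishes on the concentric box of radius $20t$, we may likewise use $\cI(t)$.

By polarisation, assume $g_1=g_2=g_3=g$. Take a smooth partition of unity made of $O(M^3)$ functions $\chi_i$ supported in boxes $B_{2\rho}(x_i)$, and one function $\chi_\infty$ that vanishes on $B_{1600r}$ and equals one off $B_{2000r}$. Set $\tilde g_i:=g-g(x_i)$. The form $\cT$ is symmetric, and vanishes when one argument is constant. Therefore
\[
2\cT(\chi_i\tilde g_i,\tilde g_i,\tilde g_i)-\cT(\chi_i,\tilde g_i^2,\tilde g_i)=2\cT(\chi_ig,g,g)-\cT(\chi_i,g^2,g).
\]
Summing over $i$ gives
\[
2\cT(g,g,g)=\sum_i\big(2\cT(\chi_i\tilde g_i,\tilde g_i,\tilde g_i)-\cT(\chi_i,\tilde g_i^2,\tilde g_i)\big)-\cT(\chi_\infty,g^2,g).
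\]
The last term has norm $\ls M^C\cI(80r)$. In the $i$-th summand, multiply the second and third arguments by a cutoff equal to one on $B_{40\rho}(x_i)$ and supported in $B_{80\rho}(x_i)$. This costs $\ls M^C\cI(2\rho)$. After the cutoff, an argument containing the $j$-th power of $\tilde g_i$ has $|\cdot|_\dagger\ls s_\rho^{\,j-1}$. The powers in each term add up to three, so each term has norm $\ls Y(2\rho)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fluct}}

\underline{Step 1: removing the short wavelengths.} Write $\nu=\nu_\varrho$ and $B=B_r$. Let $Q$ range over the boxes of radius $2\varrho$ centred on $\varrho\Z^3$. Distant spaces $V_Q$ are orthogonal, so $\sum_QP_Q\le CI$. We claim that
\begin{equation}\label{eq:lions}
T_\varrho\le C\sum_QP_Q,\qquad(1-\nu)P_B(1-\nu)\le C\sum_{Q\cap B_{2r}\ne\emptyset}P_Q .
\end{equation}
This is the usual stable decomposition argument from domain decomposition. Let $S=1-\nu^2$ or $S=(1-\nu)P_B$. For each $b\in H_R$ we have $Sb=\cL_\kappa g$ with $|\cL_\kappa g|_2+\varrho^{-2}|g|_2\le C|b|_2$. In the second case, $g$ is supported in $B_{2r}$. A smooth partition of unity gives $Sb=\sum_Q\cL_\kappa(\chi_Qg)$ with $\sum_Q|\cL_\kappa(\chi_Qg)|_2^2\le C|b|_2^2$. The Cauchy--Schwarz inequality yields $SS^*\le C\sum_QP_Q$, the sum being over the boxes that occur.

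By Lemma~\ref{lem:resample}, the second assertion of the proposition follows from the first. Set $T_{\rm low}:=\frac12\nu P_B\nu$. Since $P_B\le4T_{\rm low}+2(1-\nu)P_B(1-\nu)$, the same lemma gives
\begin{equation}\label{eq:split}
Y(r)\ls M'^{3/2}Y(2\varrho)+\cD_f(T_{\rm low}).
\end{equation}

\underline{Step 2: localisation.} Let $\xi,\mathsf z,b,b'$ be independent, with covariances $T_\varrho$, $1-T_\varrho-T_{\rm low}$, $T_{\rm low}$ and $T_{\rm low}$. Note that $b,b'\in V_{B_{2r}}$. Decompose
\[
f=f^{\rm loc}+f_0+f_1,\qquad f^{\rm loc}:=\sE_{B_{40r}^c}f,\qquad f_0:=(1-\sE_{B_{2r}})(1-\sE_{B_{40r}^c})f .
\]
Then $\|f_0\|=\cI(2r)$, and $f_1$ is invariant under translations by $V_{B_{2r}}$. Hence
\[
Z:=f^{\rm loc}(\xi+\mathsf z+b)-f^{\rm loc}(\xi+\mathsf z+b')
\]
is also the corresponding difference of $f-f_0$. In particular, $\cD_f(T_{\rm low})\le\|Z\|+2\cI(2r)$.

View $Z$ as a function of $\xi+\mathsf z$, whose covariance is at least $\frac12I$. We have $\cD_Z(\frac12P_Q)\ls Y(2\varrho)+\cI(2r)$ for all $Q$, and $\cD_Z(\frac12P_Q)=0$ if $Q$ misses $B_{40r}$. By \eqref{eq:lions} and Lemma~\ref{lem:resample},
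\begin{equation}\label{eq:Z}
\|Z-\Psi\|\ls M'^{3/2}\big(Y(2\varrho)+\cI(2r)\big),\qquad\Psi(\mathsf z,b,b'):=\E_\xi Z .
\end{equation}

\underline{Step 3: the long wavelengths.} The variable $\Psi$ has no chaos of order at most two. Three applications of Pisier's inequality give
\[
\|\Psi\|\ls\|D^3\Psi[d_1,d_2,d_3]\|,
\]
where the $d_j=(\mathsf z_j,b_j,b_j')$ are independent copies of $(\mathsf z,b,b')$.

The function $\Psi$ is invariant under translations of $\mathsf z$ by $V_{B_{40r}^c}$. We may therefore replace $u_j:=\lambda\cL_\kappa^{-1}\mathsf z_j$ by $\chi(u_j-u_j(0))$, where $\chi$ is a cutoff equal to one on $B_{40r}$ and supported in $B_{80r}$. The derivative is then the difference of two third derivatives of $\bar f-\bar f_0$, in directions $g_1,g_2,g_3$ supported in $B_{80r}$. These directions are independent of each other and of the base point. By Lemma~\ref{lem:green}(2),
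\[
\big\|\rho|\nabla g_j|_\infty+\rho^2|\nabla^2g_j|_\infty\big\|\ls s_\rho\,(M'/M)^{1/2}M'^{1/10}.
\]
Apply Lemma~\ref{lem:cubic} to $\bar f$, and \eqref{eq:ibp} to $\bar f_0$. Together with \eqref{eq:split} and \eqref{eq:Z}, this gives, for $r\ge Mr_*$,
\begin{equation}\label{eq:rec}
Y(r)\ls M'^{3/2}Y(2r/M')+M^{3/2}M'^2\,Y(2r/M)+M^C\big(\cI(2\rho)+\cI(2r)+\cI(80r)\big).
\end{equation}

\underline{Step 4: solving the recursion.} Proposition~\ref{prop:local} reads $\cI(r)\ls I_0r^\gamma$, where $I_0r^\gamma=\lambda^2r^2\theta_r^2N_r^{Ca}$. Here $\gamma\in[1.9,2]$ and $I_0\ge\lambda$. Since $\gamma>3/2$, we can choose $M'$ and then $M$ so that \eqref{eq:rec} propagates a bound $Y(r)\ls I_0r^\gamma$ from smaller scales.

It remains to show that $Y(r)\ls\lambda$ for bounded $r$. We have $f=(1-\Pi_{\le2})(F-\frac12\lambda^2(\eta,\cL^{-1}\eta))$, and the function in the last parentheses has gradient $\lambda\la\psi_0\ra$. By Pisier's inequality along $V_{B_r}$, it suffices to show that $\|\nabla\la\psi_0\ra(0)\|\ls1$.

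For a vector field $\mathbf v$, apply \eqref{eq:layer} to $g=\cL^{-1}\nabla^*\mathbf v$. The operator $\nabla\cL^{-1}\nabla^*$ is bounded on $\ell^s(\T_R)$ for $1<s<\infty$, uniformly in $R$, by the Marcinkiewicz multiplier theorem. By duality, the spatial average of $|\nabla\la\psi_0\ra|^{m/2}$ is $\ls1$ for every disorder. Translation invariance concludes. \qed

\section{Improvement of the approximation}\label{sec:improve}

We now prove $(\mathrm H_R)$. Write $N=N_R$, $\theta=\theta_R$, $s=s_R$, and set
\[
J:=\theta^{-1/1000},\qquad K:=J^{20},\qquad\ell:=R/K .
\]
Since $R>\lambda$, we have $N\le R^3$, so all the scales below are large. The constant $a$ is so small that every factor $N^{Ca}$ is at most $J^{1/100}$. We call a nonzero frequency $k$ \emph{low} if $|k|\le J/R$. There are at most $CJ^3$ low frequencies.

\subsection{The new stiffness}

By translation invariance, $\E\nabla F=0$, and $\sS:=\lambda^{-2}\E\nabla^2F$ is a symmetric convolution operator. Thus
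\begin{equation}\label{eq:chaos}
F=f+\tfrac12\lambda^2(\eta,\sS\eta)+\text{constant}.
\end{equation}

\begin{lemma}\label{lem:kappa}
There is a symmetric matrix $\kappa'$, scalar if $p=0$, such that $|\kappa'-\kappa|\lx\theta J^{1/25}$ and $|\hat\cL_{\kappa'}(k)\hat\sS(k)-1|\lx\theta J^{-5}$ for all low $k$.
\end{lemma}

\begin{proof}
Let $\rho:=R/J^4$ and $\nu=\nu_\rho$, so that $\theta_\rho\asymp\theta J^{1/25}$. Let $\mathsf k$ be the kernel of $\nu(\cL_\kappa\sS\cL_\kappa-\cL_\kappa)\nu$. It is even and sums to zero, and
\[
\mathsf k(x)=\E\,D_\nu D_{\nu(\cdot-x)}\big(F-\tfrac12(w,\cL_\kappa w)\big).
\]
Note that $|\cL_\kappa\nu|_2\le C\rho^{-7/2}$ and $|\cL_\kappa\nu|_1\le C\rho^{-2}$. One Gaussian integration by parts and Proposition~\ref{prop:height} give
\[
|\mathsf k(x)|=\lambda^{-1}\big|\E[(\psi,\cL_\kappa\nu(\cdot-x))(\eta,\cL_\kappa\nu)]\big|\lx\theta_\rho\rho^{-5}.
\]
If $|x|_\infty>200\rho$, two integrations by parts and Proposition~\ref{prop:local} give
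\[
|\mathsf k(x)|\ls\lambda^{-2}\rho^{-7}\cI(6\rho)\lx\theta_\rho^2\rho^{-5}.
\]
Define
\[
\kappa':=\kappa+\frac12\sum_{|x|_\infty\le200\rho}\mathsf k(x)\,x\otimes x .
\]
Then $|\kappa'-\kappa|\lx\theta_\rho$. If $p=0$, cubic symmetry makes $\kappa'$ scalar. Expanding $\hat{\mathsf k}(k)=\sum_x\mathsf k(x)(\cos(k\cdot x)-1)$, we get, for low $k$,
\[
|\hat{\mathsf k}(k)-k\cdot(\kappa-\kappa')k|\lx\theta_\rho\rho^2|k|^4+R^3\theta_\rho^2\rho^{-5}\lx\theta J^{-5}|k|^2 .
\]
Since $\hat\nu(k)=1+O(J^{-6})$, this means $\hat\cL_\kappa\hat\sS=1+(\hat\cL_\kappa-\hat\cL_{\kappa'})/\hat\cL_\kappa$, up to an error $\lx\theta J^{-5}$. Multiply by $\hat\cL_{\kappa'}/\hat\cL_\kappa$.
\end{proof}

\subsection{The low frequencies}

Write $\eta=\xi+\mathsf y$, with independent parts of covariances $T_\ell$ and $1-T_\ell$, and let $\bar f(\mathsf y):=\E_\xi f$. By Proposition~\ref{prop:fluct},
\begin{equation}\label{eq:gain}
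\|f-\bar f\|_{m/2}\lx\lambda^2R^2\,\theta^2K^{-0.48}.
\end{equation}
We will take a square root of this bound, which doubles the moment exponent. The next lemma recovers the same moment for the derivative of $\bar f$.

\begin{lemma}\label{lem:cond}
We have $\E[\osc\psi\mid\mathsf y]\le C\theta^{1/2}s+U_0$, where $\|U_0\|_m\lx\theta K^{-1/5}s$.
\end{lemma}

\begin{proof}
By \eqref{eq:holder}, $\osc\psi\le C\max_{x,r}(R/r)^{1/4}X_\psi(x,r)$. By Proposition~\ref{prop:height}, the scales $r<\ell$ contribute a variable whose $L^m$ norm is
\[
\lx\sum_{r<\ell}(R/r)^{1/4+3/m}\theta_rs_r\lx\theta K^{-1/5}s .
\]
For $r\ge\ell$, apply Lemma~\ref{lem:cover} with $\tau=\theta^{1/2}K^{-1/4}s$ and $r'=\ell N^{-5a}$. Contacts of size at most $\tau$ contribute at most $C\theta^{1/2}s$. The events $\mathcal G^c$ contribute a negligible term to $U_0$.

On $\mathcal G$ we have $X_\psi\le CsN^{2a}$, and the remaining contacts are covered by $N^C$ events. Given the disorder, each has probability at most $\varpi(\Gamma)$, where $\Gamma$ is the Gaussian vector \eqref{eq:Gamma} of its barrier and $0\le\varpi\le1$. By Markov's inequality,
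\[
\E\varpi(\Gamma)\le\big(N^{Ca}\theta^{1/2}K^{9/4}\big)^m\le\theta^{m/3}.
\]
The covariance of $\Gamma$ is at least $\frac12I$. Each coordinate of $\mathsf y$ has variance at most $C\ell^{-3}$, so the covariance of $\E[\Gamma\mid\mathsf y]$ has trace at most $C(A_1r'/\ell)^3+C/A_1$. For large $A_1$ and $\lambda$, the maximal correlation of $\Gamma$ and $\mathsf y$ is thus at most $m^{-1/2}$. Nelson's inequality gives
\[
\|\E[\varpi(\Gamma)\mid\mathsf y]\|_m\le\theta^{m/6}.
\]
These events contribute at most $sN^C\theta^{m/6}$ to $\|U_0\|_m$, which is negligible.
\end{proof}

\begin{lemma}\label{lem:mode}
Let $\tilde\psi:=\phi-p_R\cdot x-\lambda\sS\eta$. Let $e$ be a real Fourier mode of low frequency with $|e|_2=1$. Then $c_e:=|(e,\tilde\psi)|/(\lambda R^2)$ satisfies $\|c_e\|_m\lx\theta K^{-1/5}$.
\end{lemma}

\begin{proof}
We first bound $V(\mathsf y):=|D\bar f(\mathsf y)[e]|/(\lambda^2R^2)$. The symbol of $T_\ell$ at $e$ is at least $cK^{-4}$. Integration by parts in $\xi$ and \eqref{eq:gain} give $\|V\|_{m/2}\lx K^2\theta^2$.

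On the other hand, $D\bar f[e]=\lambda\E[(e,\tilde\psi)\mid\mathsf y]$ by \eqref{eq:chaos}. By Lemma~\ref{lem:kappa},
\[
c_e\le s^{-1}\osc\psi+\theta^{0.9}|(e,\eta)|\le s^{-1}\osc\psi+\theta^{1/2}+\theta^{1.3}(e,\eta)^2 .
\]
Lemma~\ref{lem:cond} then gives $V\le C\theta^{1/2}+U_1$, with $\|U_1\|_m\lx\theta K^{-1/5}$. Hence $V\le C(V\theta^{1/2})^{1/2}+U_1$, and
\begin{equation}\label{eq:V}
\|V\|_m\lx K\theta^{5/4}+\theta K^{-1/5}\ls\theta K^{-1/5}.
\end{equation}

Now use \eqref{eq:cheb} with $b=\pm\lambda te$, together with \eqref{eq:chaos} and $|\hat\sS|\le CR^2$ at low frequencies. For every $t>0$,
\[
c_e\le\max_\pm\frac{|f(\eta\pm te)-f(\eta)|+\cE/\beta}{t\lambda^2R^2}+Ct .
\]
Write $f=(f-\bar f)+\bar f$, and realise the shift as $\mathsf y\mapsto\mathsf y\pm te$. The symbol of $1-T_\ell$ at $e$ is at least $1/2$, so Lemma~\ref{lem:shift} applies for $t\le1$. All the variables involved have $L^{2m}$ norm at most $N^C$, by \eqref{eq:crude} and Pisier's inequality.

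Sum the resulting errors over the dyadic $t\in[N^{-1},1]$. By \eqref{eq:gain} and \eqref{eq:V}, we obtain variables $U_2,U_3$ such that, for all these $t$ simultaneously,
\[
c_e\le U_2/t+U_3+Ct,\qquad\|U_2\|_{m/2}\lx\theta^2K^{-0.48},\qquad\|U_3\|_m\lx\theta K^{-1/5}.
\]
Choosing $t$ close to $\sqrt{U_2}$ gives $\min(c_e,1)\ls\sqrt{U_2}+U_3+N^{-1}$. Finally, $\|c_e\|_q\ls N^a$ by \eqref{eq:coarse}. Thus $\|c_e\|_m\ls N^{2a}\|\min(c_e,1)\|_m+N^{-1}$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:torus}}

Let $\psi':=\phi-p_R\cdot x-w^R_{\kappa'}$. Let $\Pi$ be a smooth Fourier cutoff to $|k|\le J/R$, equal to one near $k=0$. Write $\psi'=\tilde\psi+(\lambda\sS\eta-w^R_{\kappa'})$, and sum Lemmas~\ref{lem:mode} and~\ref{lem:kappa} over the low frequencies. This gives
\[
\|\osc\Pi\psi'\|_m\lx J^3\big(\theta K^{-1/5}+\theta J^{-5}\big)s\ls\theta sJ^{-1}.
\]
The kernel of $\Pi$ decays rapidly at scale $R/J$. By Proposition~\ref{prop:height}, Lemma~\ref{lem:kappa} and Lemma~\ref{lem:green}(2),
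\[
\|\,|(1-\Pi)\psi'|_\infty\|_m\ls(R/J)^{1/4}\big\|[\psi]+[w^R_\kappa-w^R_{\kappa'}]\big\|_m\lx\theta sJ^{-1/4+1/25}.
\]
Therefore $\|\osc\psi'\|_m\ls\theta sJ^{-1/5}$. Since $J\ge\lambda^{3\cdot10^{-5}}$, this is at most $\theta s$ when $\lambda_0$ is large. We have proved $(\mathrm H_R)$ with $\kappa_R:=\kappa'$.

Lemma~\ref{lem:stiff} now gives $|\kappa_R-\kappa_{R/2}|\ls\theta_{R/2}$. Its constant depends only on $a$ and $\beta_0$, so it does not grow during the induction. The tilt was arbitrary, and the induction is complete. \qed

\appendix
\section{Properties of the Green's functions}\label{app}

We record the standard estimates used above. Let $G^n_\kappa$ be the kernel of $\cL_\kappa^{-1}$ on $\T_n$, and let $G^\infty_\kappa$ be the kernel on $\Z^3$.

\begin{lemma}\label{lem:green}
The following bounds hold uniformly in $\kappa$. In (2), $1\le s\le2q$.
\begin{enumerate}
\item For any integer $n$ and $|x|_\infty\le n/2$, we have $|\nabla G^n_\kappa(x)|\le C(1+|x|)^{-2}$ and $|\nabla(G^n_\kappa-G^\infty_\kappa)(x)|\le Cn^{-2}$.
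\item Let $u$ be a centred Gaussian field on $\T_n$ with covariance at most $\sigma^2\cL^{-2}$. Then
\[
\PP(\osc_{B_r}u>t\sigma\sqrt r)\le Ce^{-ct^2},\qquad\|[u]\|_s\ls\sigma n^{1/4}.
\]
This applies to $w^n_\kappa$ with $\sigma=C\lambda$, and to $w^n_\kappa-w^n_{\kappa'}$ with $\sigma=C\lambda|\kappa-\kappa'|$. If the covariance is at most $\sigma^2\cL^{-2}\nu_\varrho^2$, then for $j=1,2$ and $r\ge\varrho$,
\[
\big\|\max_{B_r}|\nabla^ju|\big\|_s\ls\sigma\varrho^{1/2-j}(r/\varrho)^{1/10}.
\]
\item We have $\Var(G_L\eta(x)-G_L\eta(y))\le C|x-y|$. For $u$ and $y$ as in Lemma~\ref{lem:barrier}, and $x\in B_{n/8}(y)$, we have $\Var\nabla(u-w^n_\kappa)(x)\le C\lambda^2/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $1/\hat\cL_\kappa$ into smooth pieces supported where $|k|\asymp2^{-j}$. The gradient of the $j$-th kernel is at most $C4^{-j}(1+2^{-j}|x|)^{-10}$. On the torus, only the pieces with $2^j\le Cn$ contribute, and they are periodised. Summing over $j$ gives (1).

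By (1), the squared $\ell^2$ norm of $G^n_\kappa(x-\cdot)-G^n_\kappa(y-\cdot)$ is at most $C|x-y|$. The first two bounds in (2) follow by chaining and Gaussian concentration. In the smoothed case, $\Var\nabla^ju\le C\sigma^2\varrho^{1-2j}$ for $1\le j\le4$. Apply the Sobolev inequality in boxes of side $\varrho$, followed by a union bound in $L^{\max(s,30)}$.

By reflection, $G_L$ is a signed sum of eight Green's functions of a torus of side $4L+4$. This gives the first claim in (3). For the second, consider the coefficient of $\eta_z$ in $\nabla(u-w^n_\kappa)(x)$. By (1), it is at most $C\lambda n^{-2}$ if $|x-z|\le n/4$, and at most $C\lambda|x-z|^{-2}$ otherwise. The sum of the squares is at most $C\lambda^2/n$.
\end{proof}

\end{document}
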